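\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand\g{{\mathfrak g}}
\newcommand\s{{\mathfrak s}}
\newcommand\Sch{\mathcal S}
\newcommand\E{\mathcal E}
\newcommand\K{\mathcal K}
\newcommand\U{\mathcal U}
\newcommand\bj{\mathcal J}
\newcommand\vf{\varphi}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}

\begin{document}

\title{On universal quantization of C$^*$-algebras by actions of Lie groups}
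\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every triangular $r$-matrix on a Lie group can be quantized at the level of C$^*$-algebras: there is a functor that turns any action of the group into a continuous field realizing a Drinfeld twist to all orders. Such a functor can be chosen to respect corners and leave the scalars undeformed if and only if a certain countable subgroup, the monodromy group of the $r$-matrix, is trivial. In particular, the Jordanian $r$-matrix of $SL(2,\C)$ has no C$^*$-algebraic universal deformation formula.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Our goal in this paper is to determine how far Rieffel's deformation of C$^*$-algebras by actions of~$\R^d$~\cite{Ri} extends to other Lie groups. The formal side of this question was settled long ago. Given a connected Lie group $G$ and a skew-symmetric solution $r$ of the classical Yang--Baxter equation, every action of $G$ carries a bracket defined by $r$. Drinfeld's theorem~\cite{Dr} provides a twist that quantizes all these brackets at once, that is, a universal deformation formula~\cite{GZ}. Analytic versions are known only for special groups. Negatively curved K\"ahlerian Lie groups were treated with oscillatory integrals by Bieliavsky and Gayral~\cite{BG}, building on~\cite{Bi}. A second approach, due to Kasprzak~\cite{Kas} for abelian groups and to Neshveyev and Tuset~\cite{NT} in general, starts from a dual $2$-cocycle, and such cocycles have been constructed for various groups of affine type~\cite{BGNT2,BGNT3,BGNT4}. The two approaches were compared in~\cite{BGNT1}, where an extension to a larger class of Lie groups is anticipated. All these constructions use explicit kernels, and through them the fine structure of the group.

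Our main result, Theorem~\ref{thm:main}, deals with all pairs $(G,r)$ and has two parts. The first is that a quantization always exists. We construct an exact functor that attaches to every C$^*$-algebra $A$ with an action of $G$ a continuous field $(A_\hbar)_{0\le\hbar\le\hbar_0}$ with $A_0=A$. It comes with completely positive maps $A\to A_\hbar$ whose products are described, to all orders in $\hbar$, by a Drinfeld twist quantizing $r$. The second part concerns two further properties of Rieffel's deformation: it commutes with taking corners by invariant projections, and it deforms $\C$ to $\C$. We associate with $r$ a countable subgroup $\Gamma_r\subset G$, which we call its monodromy group, and show that a quantization with both properties exists if and only if $\Gamma_r$ is trivial. This is the case when the subalgebra supporting $r$ is exponential or unimodular. It is not the case for the Jordanian $r$-matrix of the real Lie group $SL(2,\C)$, or for proper covers of the complex $ax+b$ group. For these groups there is therefore no natural deformation of the product on smooth vectors with a C$^*$-completion and the expected expansion up to $O(\hbar^2)$. So Drinfeld's theorem fails analytically in its literal form, for a global reason that formal power series do not detect. When $\Gamma_r$ is trivial, we do not prove that our quantization can be realized by a product on the smooth vectors of $A$ itself.

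The algebras $A_\hbar$ are corners of twisted crossed products, cut out by a lowest Landau level projection. This idea comes from Berezin--Toeplitz quantization~\cite{BdMG,BU,MM}, see~\cite{KMM} for the noncompact case. It is also close in spirit to the strict quantization of symplectic manifolds in~\cite{NNP} and to the microlocalized vectors of~\cite{NV}. The link between open orbits and square-integrable representations, which reappears in Proposition~\ref{prop:minimal}, is a classical part of the orbit method~\cite{Du}. First order strict quantizations exist for all almost Poisson manifolds~\cite{Li}, so the content of our existence result lies in functoriality and in the higher orders. That higher order conditions can obstruct quantization was observed by Hawkins~\cite{Haw} for the sphere, by a different mechanism.

\bigskip

\section{Preliminaries}

Throughout, $G$ is a connected Lie group with Lie algebra $\g$, and $r\in\g\otimes\g$ is a nonzero skew-symmetric solution of
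$$
[r_{12},r_{13}]+[r_{12},r_{23}]+[r_{13},r_{23}]=0.
$$
Haar measures are left-invariant and enveloping algebras are complex. On any Lie group we write
$$
(\widetilde Xf)(g)=\frac d{d\epsilon}\Big|_{\epsilon=0}f(ge^{\epsilon X}),\qquad (\underline Xf)(g)=\frac d{d\epsilon}\Big|_{\epsilon=0}f(e^{-\epsilon X}g).
$$

\subsection{The monodromy group}

Let $\s\subset\g$ be the smallest subspace with $r\in\s\otimes\s$, the \emph{support} of $r$. Choose a basis $X_1,\dots,X_{2n}$ of $\s$ such that
$$
r=\sum_{i,j}\omega_{ij}X_i\otimes X_j,\qquad (\omega_{ij})=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
$$
and declare it orthonormal. By~\cite{Dr}, $\s$ is a subalgebra and the form $\omega(X_i,X_j)=\omega_{ij}$ is a $2$-cocycle on it. Let $\hat\s=\s\oplus\R c$ be the central extension with bracket $[X,Y]+\omega(X,Y)c$. The corresponding simply connected groups form a central extension
$$
1\to\R\to\hat S\to\tilde S\to1,
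$$
as $\pi_2(\tilde S)=0$. Denote by $\iota\colon\tilde S\to G$ the homomorphism integrating $\s\subset\g$. Both $\tilde S$ and $G$ carry the left-invariant Poisson bracket $\{f,h\}=\sum\omega_{ij}(\widetilde X_if)(\widetilde X_jh)$, and on $\tilde S$ it is symplectic.

The adjoint action of $\hat S$ on $\hat\s$ factors through $\tilde S$. We define $J\colon\tilde S\to\s^*$, $J(g)(X)=J_X(g)$, by requiring that $g^{-1}$ maps $X\in\s$ to
\begin{equation}\label{eq:J}
\Ad_{g^{-1}}X+J_X(g)c.
\end{equation}
The coadjoint action on the functionals equal to $1$ on $c$ is then the affine action
$$
g\cdot\ell=\ell\circ\Ad_{g^{-1}}+J(g)
$$
of $\tilde S$ on $\s^*$, and $J(g)=g\cdot0$. Differentiating~\eqref{eq:J} we get $(\widetilde YJ_X)(g)=\omega(\Ad_{g^{-1}}X,Y)$. Hence $J$ is a local diffeomorphism and
\begin{equation}\label{eq:moment}
\{J_X,h\}=\underline Xh.
\end{equation}
The stabilizer $\Gamma=J^{-1}(0)$ is thus a discrete subgroup of $\tilde S$, and the fibers of $J$ are the cosets $g\Gamma$. The functions $J_X$ provide local coordinates, and both they and their brackets $\underline XJ_Y$ are right $\Gamma$-invariant. So right translations by $\Gamma$ are symplectomorphisms.

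\begin{definition}
The \emph{monodromy group} of $r$ is the subgroup $\Gamma_r=\iota(\Gamma)$ of $G$.
\end{definition}

If $\Gamma_r$ is trivial, then $\Gamma$ lies in the discrete normal subgroup $\ker\iota$, so it is central. In this case we put $S=\tilde S/\Gamma$, and otherwise we put $S=\tilde S$. In both cases $\iota$ and $J$ are defined on $S$, and in the first case $J$ is injective on~$S$.

\begin{lemma}\label{lem:cocycle}
There is a central extension of $S$ by $\R$ with Lie algebra $\hat\s$. It has a smooth section $\kappa$ such that $\kappa(e^X)=e^X$ for small $X\in\s$. The cocycle $\sigma$ defined by $\kappa(g)\kappa(h)=e^{\sigma(g,h)c}\kappa(gh)$ satisfies
$$
\sigma(e^X,e^Y)=\tfrac12\omega(X,Y)+O\big((|X|+|Y|)^3\big)\quad\text{and}\quad\sigma(e^X,e^{-X})=0
$$
for small $X$ and $Y$.
\end{lemma}

\bp
If $S=\tilde S$, we take $\hat S$. If $\Gamma$ is central, its preimage in $\hat S$ acts trivially on $\hat\s$ by~\eqref{eq:J}, so it is central too. Since $\R$ is divisible, this preimage splits as $\R\times\Gamma$, and we take $\hat S/\Gamma$. A principal $\R$-bundle has a smooth section with a prescribed germ at one point. The formulas for $\sigma$ follow from the Baker--Campbell--Hausdorff formula.
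\ep

\subsection{Universal quantizations}

By a \emph{$G$-algebra} we mean a C$^*$-algebra $A$ with a strongly continuous action $\alpha$ of $G$. Morphisms are equivariant $*$-homomorphisms, and $A^\infty$ is the Fr\'echet algebra of smooth elements. For $F=\sum_k u_k\otimes v_k\in\U(\g)\otimes\U(\g)$ and $a,b\in A^\infty$ we write $F(a,b)=\sum_k(u_ka)(v_kb)$.

\begin{definition}\label{def:uq}
A \emph{universal quantization} of $r$ consists of functors $A\mapsto A_\hbar$ from $G$-algebras to C$^*$-algebras, for $0<\hbar\le\hbar_0$, and of natural $*$-preserving linear maps $Q_\hbar\colon A^\infty\to A_\hbar$ with the following properties, for all $A$ and $a,b\in A^\infty$:
\begin{enumerate}
\item[(Q1)] $Q_\hbar(ab)=Q_\hbar(a)Q_\hbar(b)$ if $a$ or $b$ is $G$-invariant;
\item[(Q2)] $\|Q_\hbar(a)\|\to\|a\|$ as $\hbar\to0$;
\item[(Q3)] $\|Q_\hbar(a)Q_\hbar(b)-Q_\hbar(ab+\hbar F_1(a,b))\|=O(\hbar^2)$, where $F_1$ is a fixed element of $\U(\g)\otimes\U(\g)$ with $F_1-(F_1)_{21}=ir$.
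\end{enumerate}
It is \emph{tight} if $Q_\hbar(q)A_\hbar Q_\hbar(q)=\C Q_\hbar(q)$ for all $\hbar$ and all invariant projections $q\in A$ with $qAq=\C q$.
\end{definition}

A quantization is tight if the functors commute with taking corners by invariant projections and $\C_\hbar=\C$. By (Q1) it is also tight if the maps $Q_\hbar$ have dense range. The latter holds for every \emph{universal deformation}, by which we mean a universal quantization such that $A_\hbar$ is a completion of $A^\infty$ with respect to a new product and $Q_\hbar$ is the inclusion map. The basic example is Rieffel's deformation~\cite{Ri}.

Naturality makes all the estimates uniform.

\begin{lemma}\label{lem:uniform}
For any universal quantization the maps $Q_\hbar$ are continuous. On bounded subsets of $A^\infty$ they are uniformly bounded as $\hbar\to0$, and the estimate {\rm(Q3)} is uniform.
\end{lemma}

\bp
A bounded family $(a_i)_{i\in I}$ in $A^\infty$ is a single smooth element of the $G$-algebra of continuous elements of $\ell^\infty(I;A)$. Apply the axioms to this algebra, and use that the evaluation maps induce contractions. Continuity follows because $Q_\hbar$ maps bounded subsets of a Fr\'echet space to bounded sets.
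\ep

\bigskip

\section{Construction of a quantization}

Every $G$-algebra is an $S$-algebra via $\iota$, so in this section we work with $S$-algebras. We pass to unitizations whenever convenient.

\subsection{A projection in the twisted group algebra}

Let $A\rtimes_\hbar S$ be the reduced crossed product twisted by $e^{i\sigma/\hbar}$. It is the norm closure of the operators $\int f(g)u_g\,dg$, $f\in L^1(S;A)$, on the Hilbert module $L^2(S)\otimes A$, where
$$
(a\xi)(g)=\alpha_{g^{-1}}(a)\xi(g),\qquad (u_h\xi)(g)=e^{i\sigma(h,h^{-1}g)/\hbar}\xi(h^{-1}g).
$$
We write $C^*_\hbar(S)$ for $\C\rtimes_\hbar S$.

Put $\hbar=t^2$, where $t\ne0$ is allowed to have either sign. Fix an even function $\chi\in C_c^\infty(\s)$ with small support such that $0\le\chi\le1$ and $\chi=1$ near $0$. For a Schwartz function $f\in\Sch(\s;A^\infty)$ define
$$
[f]_t=\int_\s\chi(tX)f(X)u_{e^{tX}}\,dX\in A\rtimes_\hbar S.
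$$
Then $\|[f]_t\|\le\|f\|_1$. For scalar $f$ we have $[f]_t^*=[f^*]_t$, where $f^*(X)=\overline{f(-X)}$. In the limit $t\to0$ the product of these elements becomes the twisted convolution
$$
(f_1\times f_2)(Z)=\int_\s f_1(X)f_2(Z-X)e^{i\omega(X,Z)/2}\,dX.
$$
The precise statement is as follows. Its proof is given in Appendix~\ref{ap:A}.

\begin{lemma}\label{lem:conv}
For $f_1,f_2\in\Sch(\s;A^\infty)$ there is a smooth map $[-1,1]\ni t\mapsto h_t\in\Sch(\s;A^\infty)$ such that $h_0=f_1\times f_2$, the sets $t\supp h_t$ lie in a fixed small ball, and
$$
[f_1]_t[f_2]_t=\int_\s h_t(Z)u_{e^{tZ}}\,dZ.
$$
If $f_1=k_1\otimes a$ and $f_2=k_2\otimes b$, then every Taylor coefficient of $h_t$ at $t=0$ is a finite sum of terms $k\otimes a(vb)$, with $k\in\Sch(\s)$ and $v\in\U(\s)$ independent of $A$, $a$ and $b$.
\end{lemma}

Denote by $\E_k$ the space of families $x_t\in A\rtimes_{t^2}S$, defined for small $t\neq0$, for which there are $f_k,f_{k+1},\ldots\in\Sch(\s;A^\infty)$ with
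$$
\Big\|x_t-\sum_{j=k}^{N-1}t^j[f_j]_t\Big\|=O(|t|^N)\quad\text{for all }N>k.
$$
We call $f_k$ a \emph{leading coefficient} of $x$; its uniqueness will not be needed. By Lemma~\ref{lem:conv} we have $\E_k\E_l\subset\E_{k+l}$, and leading coefficients multiply by $\times$. The spaces $\E_k$ are $A^\infty$-bimodules, because $a[f]_t=[af]_t$ and
\begin{equation}\label{eq:right}
[f]_ta=\big[X\mapsto f(X)\alpha_{e^{tX}}(a)\big]_t,
\end{equation}
where $\alpha_{e^{tX}}(a)$ has the Taylor series $\sum_j t^jX^ja/j!$.

We also need a Hilbert space version of the lemma. For $f\in\Sch(\s)$ let $f^t\in L^2(S)$ be $|t|^n$ times the function in $L^1(S)$ that defines $[f]_t$. With Haar measure suitably normalized, we have, as $t\to0$,
\begin{equation}\label{eq:L2}
(f_1^t,f_2^t)\to(f_1,f_2)\quad\text{and}\quad\|[f_1]_tf_2^t-(f_1\times f_2)^t\|_2\to0.
\end{equation}

Consider now the Gaussian $P(X)=(2\pi)^{-n}e^{-|X|^2/4}$. It is the vacuum projection of the Weyl calculus: $P=P^*=P\times P$, and
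\begin{equation}\label{eq:vac}
P\times f\times P=P\otimes\nu(f),\quad\text{where}\quad\nu(f)=\int_\s f(X)e^{-|X|^2/4}\,dX.
\end{equation}
The element $b_t=[P]_t\in C^*_\hbar(S)$ is self-adjoint, $b_t=b_{-t}$, and $b^2-b\in\E_1$. So for small $t$ its spectrum is concentrated near $\{0,1\}$, and we can define a projection
$$
p_t=1_{(1/2,\infty)}(b_t)\in C^*_\hbar(S).
$$
It depends only on $\hbar$, and $p_t=b_ty_t$ with $\|y_t\|\le2$.

\begin{lemma}\label{lem:p}
The family $p$ belongs to $\E_0$ and has leading coefficient $P$.
\end{lemma}

\bp
Put $b^{(0)}=b$, $b^{(m+1)}=3(b^{(m)})^2-2(b^{(m)})^3$ and $d_m=(b^{(m)})^2-b^{(m)}$. Then
$$
d_{m+1}=d_m^2(4d_m-3),\qquad b^{(m+1)}-b^{(m)}=d_m(1-2b^{(m)}).
$$
Hence $d_m$ and $b^{(m+1)}-b^{(m)}$ lie in $\E_{2^m}$, so the expansions of the $b^{(m)}$ can be chosen to stabilize in every order. By functional calculus, $\|p_t-b_t^{(m)}\|\le2\|(d_m)_t\|=O(|t|^{2^m})$.
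\ep

\subsection{Quantization maps}

For small $\hbar$ we define
\begin{equation}\label{eq:def}
A_\hbar=p_t(A\rtimes_\hbar S)p_t,\qquad Q_\hbar(a)=p_tap_t\quad(a\in A).
\end{equation}
For $a\in A^\infty$ the family $Q(a)$ lies in $\E_0$ and has leading coefficient $P\otimes a$.

\begin{proposition}\label{prop:exp}
We have $\|Q_\hbar(a)\|\to\|a\|$ for all $a\in A$. There is a Drinfeld twist $F=\sum_{k\ge0}\hbar^kF_k\in(\U(\s)\otimes\U(\s))[[\hbar]]$, independent of $A$, with $F_0=1$ and
$$
F_1=\frac i2\,r-\frac12\sum_jX_j\otimes X_j,
$$
such that for all $a,b\in A^\infty$ and all $N$
\begin{equation}\label{eq:exp}
\Big\|Q_\hbar(a)Q_\hbar(b)-\sum_{k<N}\hbar^kQ_\hbar(F_k(a,b))\Big\|=O(\hbar^N).
\end{equation}
\end{proposition}

\bp
By~\eqref{eq:L2} the unit vectors $\xi_t=P^t/\|P^t\|_2$ satisfy $\|p_t\xi_t-\xi_t\|\to0$, and the measures $|\xi_t|^2dg$ concentrate at $e$. So the compression of $Q_\hbar(a)$ by $\xi_t$, which is an element of $A$, tends to $a$. Since $\|Q_\hbar(a)\|\le\|a\|$, this proves the first claim.

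Suppose $x\in\E_k$ satisfies $x=pxp$ and has leading coefficient $f$. Then $P\times f\times P$ is also a leading coefficient of $x$, so by~\eqref{eq:vac}
$$
x-t^kQ(\nu(f))\in\E_{k+1}.
$$
The new family again lies in the corner defined by $p$. Starting from $x=Q(a)Q(b)$ and iterating, we obtain an asymptotic expansion
$$
Q_\hbar(a)Q_\hbar(b)\sim\sum_kt^kQ_\hbar(C_k(a,b)),\qquad C_0(a,b)=ab.
$$
By Lemma~\ref{lem:conv}, identity~\eqref{eq:right} and the Leibniz rule, every coefficient that occurs in this process is a finite sum of terms $h\otimes(va)(wb)$, with $h\in\Sch(\s)$ and $v,w\in\U(\s)$ independent of $A$, $a$ and $b$. Thus $C_k\in\U(\s)\otimes\U(\s)$.

By the first claim, the coefficients of an expansion of the form $\sum t^kQ_\hbar(c_k)$ are unique. Our expansion holds for both signs of $t$, while $Q_\hbar$ depends only on $t^2$. Hence the odd terms vanish, which gives~\eqref{eq:exp} with $F_k=C_{2k}$. Uniqueness also shows that $F(a,b)$ is an associative product on $A^\infty[[\hbar]]$, with unit $1$ if $A$ is unital. For the unitization of $C_0(S)$, with $S$ acting by right translations, these are exactly the cocycle and counit identities for $F$.

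It remains to compute $F_1$. We have
$$
Q(a)Q(b)-Q(ab)=p[p,a][p,b]p.
$$
By~\eqref{eq:right}, $[p,a]\in\E_1$ has leading coefficient $\sum_ix_iP\otimes X_ia$, where $x_i$ are the coordinates on $\s$. Therefore $F_1=\sum\nu(x_iP\times x_jP)\,X_i\otimes X_j$. With the matrix $M=\frac12(\delta_{ij}-i\omega_{ij})$ we get
$$
\nu(x_iP\times x_jP)=(2\pi)^{-2n}\iint x_iy_j\,e^{-(|X|^2+|Y|^2+2X\cdot MY)/2}\,dX\,dY.
$$
As $MM^T=M^TM=0$, the matrix $\left(\begin{smallmatrix}1&M\\M^T&1\end{smallmatrix}\right)$ has determinant $1$ and inverse $\left(\begin{smallmatrix}1&-M\\-M^T&1\end{smallmatrix}\right)$. So the integral equals $-M_{ij}$.
\ep

\begin{theorem}\label{thm:exist}
There is $\hbar_0>0$ such that~\eqref{eq:def} defines a universal quantization of $r$ with the following additional properties.
\begin{enumerate}
\item[(i)] The maps $Q_\hbar\colon A\to A_\hbar$ are completely positive contractions. With $A_0=A$ and $Q_0=\mathrm{id}$, the algebras $A_\hbar$ form a continuous field over $[0,\hbar_0]$ in which the sections $\hbar\mapsto Q_\hbar(a)$ are continuous.
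\item[(ii)] The expansion~\eqref{eq:exp} holds to all orders.
\item[(iii)] The functors $A\mapsto A_\hbar$ are exact, and $Q_\hbar(q)A_\hbar Q_\hbar(q)=(qAq)_\hbar$ for every invariant projection $q\in A$.
\end{enumerate}
\end{theorem}

\bp
Functoriality and naturality are clear. Invariant elements commute with $p_t$, which gives (Q1). Together with $q(A\rtimes_\hbar S)q=(qAq)\rtimes_\hbar S$, it also gives the second part of (iii). Proposition~\ref{prop:exp} gives (Q2), (Q3) and (ii).

For the remaining statements we use two results of Kirchberg and Wassermann: connected locally compact groups are exact~\cite{KW2}, and the reduced crossed product of a continuous field by a fiberwise action of an exact group is a continuous field~\cite{KW1}. Let $v^\hbar$ be the regular projective representation of $S$ with cocycle $e^{-i\sigma/\hbar}$, and put $\K=\K(L^2(S))$. The stabilization trick~\cite{PR} identifies $(A\rtimes_\hbar S)\otimes\K$ with the ordinary reduced crossed product of $A\otimes\K$ by $\alpha\otimes\Ad v^\hbar$. Since $v^\hbar_g$ is jointly strongly continuous in $(\hbar,g)$, these actions define an action on $C(I;A\otimes\K)$ for each compact interval $I\subset(0,\infty)$. It follows that the functors $A\mapsto A\rtimes_\hbar S$ are exact. It also follows that the algebras $A\rtimes_\hbar S$, $\hbar>0$, form a continuous field in which continuous maps into $L^1(S;A)$ define continuous sections.

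In particular, $b_t$ and hence $p_t$ are continuous sections. Compressing by $p_t$ we get exactness of $A\mapsto A_\hbar$ and a continuous field over $(0,\hbar_0]$. Consider its continuous sections $x$ such that $\|x_\hbar-Q_\hbar(a)\|\to0$ for some $a\in A$, and put $x_0=a$. By Proposition~\ref{prop:exp} and density of $A^\infty$ in $A$, these sections form a C$^*$-algebra and their norms are continuous at $0$. This proves (i).
\ep

\subsection{Deformation of the scalars}

By Theorem~\ref{thm:exist}(iii), our quantization is tight exactly when $p_tC^*_\hbar(S)p_t=\C p_t$. This is a global question about $S$. It is answered by the following consequence of the fact that the action on $\s^*$ is affine. Fix a Riemannian metric on $S$ and put $w(g)=\min\{1,\dist(g,e)\}$.

\begin{lemma}\label{lem:sep}
Assume $J$ is injective on $S$. There is $C>0$ such that $g\cdot\ell_2=\ell_1$ implies $w(g)\le C(|\ell_1|+|\ell_2|)$.
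\end{lemma}

\bp
Since $w\le1$, we may assume that $\ell_1$ and $\ell_2$ are small. Then $\ell_i=J(g_i)$ with $\dist(g_i,e)\le C'|\ell_i|$. We get $J(gg_2)=J(g_1)$, so $g=g_1g_2^{-1}$.
\ep

\begin{proposition}\label{prop:minimal}
If $\Gamma_r$ is trivial, then $p_tC^*_\hbar(S)p_t=\C p_t$ for all sufficiently small $\hbar$.
\end{proposition}

\bp
We take $t>0$. Using $\kappa$, identify $L^2(S)$ with a space of functions on the central extension of $S$ satisfying $\xi(xe^{zc})=e^{-iz/\hbar}\xi(x)$. Then $u_h$ is the left translation by $\kappa(h)$. The von Neumann algebra $N=C^*_\hbar(S)''$ is in standard form on $L^2(S)$, with modular conjugation
$$
(\bj\xi)(x)=\Delta_S(x)^{-1/2}\,\overline{\xi(x^{-1})}.
$$
The corner $p_tNp_t$ acts faithfully on $H_t=p_t\bj p_t\bj L^2(S)$, see~\cite[Lemma~2.6]{Haa}. So it suffices to show that $\dim H_t\le1$ for small $t$.

Let $\xi\in H_t$ be a unit vector. We first show that it is concentrated near $e$. As $\xi=b_ty_t\xi$, the function $\xi$ is smooth. For $X\in\s$, the operator $\underline X$ is the generator of the group $u_{e^{\epsilon X}}$. Let $\beta_t\in C_c^\infty(S)$ be the function defining $b_t$. In terms of the section $\kappa$, the operator $\underline Xb_t$ is then defined by the function
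$$
g\mapsto\frac d{d\epsilon}\Big|_{\epsilon=0}e^{i\sigma(e^{\epsilon X},e^{-\epsilon X}g)/t^2}\beta_t(e^{-\epsilon X}g).
$$
The $\epsilon$-derivative of $\sigma$ in this formula vanishes at $g=e$, and $\beta_t$ is a Gaussian of width $t$. So this function has $L^1$-norm at most $C|X|/t$. The same argument applies to $\bj\xi\in H_t$, and $\bj\underline X\bj$ differs from $\widetilde X$ by a constant independent of $t$. Therefore
\begin{equation}\label{eq:der}
\|\underline X_j\xi\|_2\le C/t,\qquad\|\widetilde X_j\xi\|_2\le C/t.
\end{equation}
On the other hand, by~\eqref{eq:J} we have at every point $x$ lying over $g\in S$
$$
(\underline X\xi)(x)=-\big((\Ad_{g^{-1}}X)^{\sim}\xi\big)(x)+\frac i\hbar J_X(g)\xi(x).
$$
If $\xi(x)\ne0$, this implies $g\cdot\ell_2=\ell_1$, where
$$
\ell_1(X)=\operatorname{Re}\frac{-i\hbar(\underline X\xi)(x)}{\xi(x)},\qquad\ell_2(X)=\operatorname{Re}\frac{i\hbar(\widetilde X\xi)(x)}{\xi(x)}.
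$$
Lemma~\ref{lem:sep} now gives the pointwise bound $w|\xi|\le C\hbar\sum_j(|\underline X_j\xi|+|\widetilde X_j\xi|)$. Hence, by~\eqref{eq:der},
\begin{equation}\label{eq:loc}
\|w\xi\|_2\le Ct.
\end{equation}

Suppose that $\dim H_t\ge2$ along a sequence $t\to0$. Choose unit vectors $\xi_t\in H_t$ orthogonal to $P^t$, and put $\eta_t(X)=t^n\xi_t(e^{tX})$. On any fixed ball in $\s$ the operator $t\underline X_j$ becomes $-\partial_j$, up to a first order operator with coefficients $O(t)$ and a bounded function. So by~\eqref{eq:der} the functions $\eta_t$ are bounded in the Sobolev space $H^1$ of this ball. By Rellich's theorem a subsequence converges in $L^2_{\mathrm{loc}}(\s)$ to a function $\eta$. By~\eqref{eq:loc} the mass of $\xi_t$ outside the ball of radius $Rt$ is $O(R^{-2})$, uniformly in small $t$. Hence $\|\eta\|_2=1$ and $(\xi_t,f^t)\to(\eta,f)$ for all $f\in\Sch(\s)$.

Clearly $\|\bj f^t-(f^*)^t\|_2\to0$. Together with~\eqref{eq:L2} this gives
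$$
\|p_t\bj p_t\bj f^t-(P\times f\times P)^t\|_2\to0.
$$
It follows that $(\eta,f)=(\eta,P\times f\times P)$, which by~\eqref{eq:vac} is a multiple of $(\eta,P)=0$. Thus $\eta=0$, a contradiction.
\ep

\begin{remark}
For the translation action we have $C_0(S)\rtimes_\hbar S\cong\K(L^2(S))$, so $C_0(S)_\hbar\cong\K(p_tL^2(S))$. If $\Gamma_r$ is trivial, the proposition says that the regular projective representation commuting with $u$ is irreducible on $p_tL^2(S)$. So the function algebra deforms to the compact operators on the space of a square-integrable irreducible projective representation, as it does for K\"ahlerian Lie groups~\cite{BG,BGNT1}.
\end{remark}

\bigskip

\section{The monodromy obstruction}

We now consider an arbitrary universal quantization of $r$. Our plan is to lift a Hamiltonian isotopy that joins $e$ to an element of $\Gamma_r$ to a path of unitaries. A matrix coefficient of the resulting unitary lies in a corner that should consist of scalars, but it acts as a nontrivial translation.

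\subsection{A Hamiltonian isotopy}

\begin{lemma}\label{lem:iso}
For $\gamma\in\Gamma$ there are a neighborhood $O$ of $e$ in $G$ and a smooth family of real functions $h_\tau\in C_c^\infty(G)$, $0\le\tau\le1$, supported in one compact set, such that the flow $\vf_\tau$ of the vector fields $\{h_\tau,\cdot\}$ has the following properties:
\begin{enumerate}
\item[(i)] $\vf_1(z)=z\iota(\gamma)$ for $z\in O$;
\item[(ii)] for every $Y\in\g$ the function $k_Y=\int_0^1(\underline Yh_\tau)\circ\vf_\tau\,d\tau$ vanishes on $O$.
\end{enumerate}
\end{lemma}

\bp
The right translation by $\gamma$ on $\tilde S$ is the composition of the left translation by $\gamma$ with a symplectomorphism fixing $e$. The first factor is joined to the identity by left translations. The germ of the second at $e$ is joined to its linear part by rescaling in a Darboux chart, and then to the identity, as the symplectic group is connected. We thus get a ball $B\ni e$ and a smooth family of symplectic embeddings $\psi_\tau\colon B\to\tilde S$ with $\psi_0(s)=s$ and $\psi_1(s)=s\gamma$. Since $B$ is contractible, this family is generated by vector fields $\{H_\tau,\cdot\}$, for a smooth family of functions $H_\tau$ on $\psi_\tau(B)$.

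Let $T\subset G$ be a small submanifold through $e$ whose tangent space at $e$ is complementary to $\s$. After shrinking $T$ and $B$, the maps
$$
\Psi_\tau(m,s)=m\,\iota(\psi_\tau(s))
$$
are open embeddings of $T\times B$ into $G$ for all $\tau$. Take $\theta\in C_c^\infty(T\times B)$ equal to $1$ near $(e,e)$, put
$$
h_\tau(\Psi_\tau(m,s))=\theta(m,s)H_\tau(\psi_\tau(s)),
$$
and extend $h_\tau$ by zero. The map $(m,s)\mapsto m\iota(s)$ intertwines the vector fields $\widetilde X$, $X\in\s$. Hence $\vf_\tau(m\iota(s))=\Psi_\tau(m,s)$ for $(m,s)$ near $(e,e)$, which gives~(i).

For (ii), fix such $(m,s)$ and write $e^{-\epsilon Y}m=m(\epsilon)\iota(s(\epsilon))$, with $m(\epsilon)\in T$ and $s(\epsilon)$ a curve through $e$ in $\tilde S$. Put $X=-s'(0)\in\s$. By~\eqref{eq:moment},
$$
(\underline Yh_\tau)(\Psi_\tau(m,s))=(\underline XH_\tau)(\psi_\tau(s))=\{J_X,H_\tau\}(\psi_\tau(s))=-\frac d{d\tau}J_X(\psi_\tau(s)).
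$$
Therefore $k_Y(m\iota(s))=J_X(s)-J_X(s\gamma)=0$.
\ep

\subsection{A test algebra}

Let $\lambda$ and $\rho$ be the left and right regular unitary representations of $G$. Let $D$ be the $G$-algebra of all elements of $B(\C\oplus L^2(G))$ that are continuous for $\Ad(1\oplus\rho)$. The projection $q$ onto $\C$ is invariant, and $qDq=\C q$. We will use three other kinds of smooth elements of $D$:
\begin{itemize}
\item the invariant unitaries $1\oplus\lambda_g$, which we denote again by $\lambda_g$, and their weak integrals $\lambda(k)$ for $k\in C_c(G)$;
\item the multiplication operators $0\oplus f$ for $f\in C_c^\infty(G)$, which we denote by~$f$;
\item the vectors $\xi\in C_c^\infty(G)\subset L^2(G)$, viewed as operators $\C\to L^2(G)$.
\end{itemize}

\begin{proposition}\label{prop:obstr}
If $\Gamma_r$ is nontrivial, then for every universal quantization of $r$ we have $Q_\hbar(q)D_\hbar Q_\hbar(q)\ne\C Q_\hbar(q)$ for all sufficiently small $\hbar$.
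\end{proposition}

\bp
Assume that equality holds along a sequence $\hbar\to0$, and take $\gamma\in\Gamma$. We will show that $\iota(\gamma)=e$. Let $h_\tau$, $\vf_\tau$ and $O$ be as in Lemma~\ref{lem:iso}.

Consider the $G$-algebra $A=C_0(G)^+\otimes D$, where $G$ acts diagonally and by right translations on the unitization $C_0(G)^+$. We identify $D$ with $1\otimes D$ and write $Q$ for $Q_\hbar$. All computations take place in the C$^*$-subalgebra of $A_\hbar$ generated by the range of $Q$, which by (Q1) has unit $Q(1)$. We use Lemma~\ref{lem:uniform} without further mention. In particular, $Q(a)Q(b)=Q(ab)+O(\hbar)$.

Define unitaries $U_\tau$ by
$$
\frac{dU_\tau}{d\tau}=\frac i\hbar Q(h_\tau)U_\tau,\qquad U_0=Q(1).
$$
They lie in the image of $D_\hbar$. Fix $\xi\in C_c^\infty(O)$ with $\|\xi\|_2=1$ and put $\zeta=U_1Q(\xi)$. Then $\|\zeta\|\to1$.

\smallskip
\emph{Step 1. An Egorov theorem.} The functions $f_1(y)+f_2(z)+f_3(y,z)$ on $G\times G$, with all $f_i$ smooth and compactly supported, form a commutative $G$-invariant subalgebra $\mathcal C$ of $A^\infty$. Here $y$ refers to the factor $C_0(G)^+$ and $z$ to the factor $D$. By (Q3), on $\mathcal C$ we have
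$$
[Q(f),Q(f')]=i\hbar Q(r(f,f'))+O(\hbar^2).
$$
The vector field $r(h_\tau,\cdot)$, with $h_\tau$ a function of $z$, multiplies $y$ and $z$ on the right by the same group elements. So its flow is
$$
\Phi_\tau(y,z)=(yz^{-1}\vf_\tau(z),\vf_\tau(z)),
$$
and this flow preserves $\mathcal C$. For $f\in\mathcal C$ and a fixed $\tau_0$, put $f_\tau=f\circ\Phi_{\tau_0}\circ\Phi_\tau^{-1}$. Then $df_\tau/d\tau=r(f_\tau,h_\tau)$, whence
$$
\frac d{d\tau}\big(U_\tau^*Q(f_\tau)U_\tau\big)=U_\tau^*\Big(Q(r(f_\tau,h_\tau))+\frac i\hbar[Q(f_\tau),Q(h_\tau)]\Big)U_\tau=O(\hbar).
$$
Integrating from $0$ to $\tau_0$ we get
\begin{equation}\label{eq:egorov}
U_\tau^*Q(f)U_\tau=Q(f\circ\Phi_\tau)+O(\hbar).
\end{equation}
The estimate is uniform in $\tau$, and in $f$ running over a smooth family with a compact parameter space.

\smallskip
\emph{Step 2. The element $\zeta$ does not oscillate.} By (Q1), the elements $V_g=Q(\lambda_g)$ form a unitary representation of $G$, possibly discontinuous, and $V_gQ(a)V_g^*=Q(\lambda_ga\lambda_g^*)$. Hence $V_gU_\tau V_g^*$ is defined by the same equation as $U_\tau$, but with the left translates of $h_\tau$. So $g\mapsto V_g\zeta$ is smooth. By Duhamel's formula and~\eqref{eq:egorov},
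\begin{align*}
\frac d{d\epsilon}\Big|_{\epsilon=0}V_{e^{\epsilon Y}}\zeta&=\frac i\hbar U_1\Big(\int_0^1U_\tau^*Q(\underline Yh_\tau)U_\tau\,d\tau\Big)Q(\xi)+U_1Q(\underline Y\xi)\\
&=\frac i\hbar U_1Q(k_Y)Q(\xi)+O(1).
\end{align*}
By Lemma~\ref{lem:iso}(ii) we have $k_Y\xi=0$, so the whole expression is $O(1)$. Thus
\begin{equation}\label{eq:freq}
\|V_{e^Y}\zeta-\zeta\|\le C|Y|,
\end{equation}
with $C$ independent of $\hbar$.

\smallskip
\emph{Step 3. A nonzero matrix coefficient.} We claim that
\begin{equation}\label{eq:int}
Q(\lambda(k))\zeta=\int_Gk(g)V_g\zeta\,dg\quad\text{for}\quad k\in C_c(G).
\end{equation}
The map $Q$ is a $*$-homomorphism on invariant elements, and $g\mapsto\lambda_g\lambda(k')$ is norm continuous for $k'\in C_c(G)$. So~\eqref{eq:int} holds with $\zeta$ replaced by any element of the closed subspace
$$
L=\{x: Q(\lambda(k_m))x\to x\},
$$
where $(k_m)$ is an approximate unit of nonnegative functions in $C_c(G)$ with shrinking supports. In $A^\infty$ we have $\lambda(k_m)\xi\to\xi$ and $[\lambda(k_m),h_\tau]\to0$. By (Q1) and continuity of $Q$, it follows that $Q(\xi)\in L$ and $Q(h_\tau)L\subset L$. The Dyson series for $U_1$ now gives $\zeta\in L$, proving the claim.

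By~\eqref{eq:freq} and~\eqref{eq:int} we can choose $k$, independent of $\hbar$, such that $\|Q(\lambda(k))\zeta-\zeta\|\le1/4$. Choose also $f_0\in C_c^\infty(G)$ with $0\le f_0\le1$ and $f_0=1$ on $\vf_1(\supp\xi)$. By~\eqref{eq:egorov}, $Q(f_0)\zeta=\zeta+O(\hbar)$. For $K=f_0\lambda(k)\in D^\infty$ we therefore have
$$
\liminf\|Q(K)\zeta\|\ge3/4.
$$
The operator $K$ on $L^2(G)$ is Hilbert--Schmidt. So it lies within $1/4$ in norm of a finite sum $\sum_j\eta_j'\eta_j^*$ with $\eta_j,\eta_j'\in C_c^\infty(G)$. Using (Q2) we get
$$
\liminf\Big\|\sum_jQ(\eta_j')Q(\eta_j)^*\zeta\Big\|\ge1/2.
$$
After passing to a subsequence we find $\eta=\eta_j$ such that
$$
x=Q(\eta)^*U_1Q(\xi)
$$
has norm bounded away from zero. Since $\xi=\xi q$ and $\eta=\eta q$, this element comes from $Q(q)D_\hbar Q(q)$. By our assumption $x=s_\hbar Q(q)$, with scalars $s_\hbar$ bounded away from zero.

\smallskip
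\emph{Step 4. Conclusion.} Take $f\in C_c^\infty(G)$ and put $f_\gamma(y)=f(y\iota(\gamma))$. By Lemma~\ref{lem:iso}(i) we have $((f\otimes1)\circ\Phi_1)\xi=\xi(f_\gamma\otimes1)$ in $A$. Also, $f\otimes1$ commutes with $\eta^*$. So by~\eqref{eq:egorov}, modulo $O(\hbar)$,
$$
Q(f\otimes1)x=Q(\eta)^*Q(f\otimes1)U_1Q(\xi)=Q(\eta)^*U_1Q((f\otimes1)\circ\Phi_1)Q(\xi)=xQ(f_\gamma\otimes1).
$$
Hence $s_\hbar Q((f-f_\gamma)\otimes q)\to0$, and (Q2) gives $f=f_\gamma$. As $f$ was arbitrary, $\iota(\gamma)=e$.
\ep

\subsection{Main result and examples}

\begin{theorem}\label{thm:main}
Let $G$ be a connected Lie group and $r\ne0$ a skew-symmetric solution of the classical Yang--Baxter equation on its Lie algebra.
\begin{enumerate}
\item[(a)] There is a universal quantization of $r$ with properties {\rm(i)--(iii)} of Theorem~\ref{thm:exist}.
\item[(b)] A tight universal quantization of $r$ exists if and only if the monodromy group $\Gamma_r$ is trivial. In that case the quantization in {\rm(a)} can be chosen tight.
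\end{enumerate}
In particular, if $\Gamma_r$ is nontrivial, then $r$ admits no universal deformation.
\end{theorem}

\bp
Part (a) is Theorem~\ref{thm:exist}. If $\Gamma_r$ is trivial, then after decreasing $\hbar_0$ this quantization is tight by Proposition~\ref{prop:minimal}. If $\Gamma_r$ is nontrivial, no universal quantization is tight by Proposition~\ref{prop:obstr}. Finally, universal deformations are tight.
\ep

The monodromy group is easy to compute in many cases.

\begin{corollary}
If the support $\s$ of $r$ is exponential or unimodular, then $r$ has a tight universal quantization.
\end{corollary}

\bp
If $\s$ is exponential, then so is $\hat\s$. Coadjoint stabilizers in exponential groups are connected~\cite{Ber}, so the discrete group $\Gamma$ is trivial.

In the unimodular case we use a known argument, cf.~\cite{LM}. The Pfaffian of the form $\omega+\ell([\cdot,\cdot])$ is a polynomial in $\ell\in\s^*$ that is invariant under the affine action. It is a nonzero constant on the open orbit of $0$, hence on all of $\s^*$. Therefore every orbit is open, so $\tilde S/\Gamma\cong\s^*$. This space is simply connected, so $\Gamma$ is trivial.
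\ep

This covers all invariant symplectic forms on negatively curved K\"ahlerian Lie groups, as these groups are exponential.

Assume now that $\omega=\ell_0([\cdot,\cdot])$ for some $\ell_0\in\s^*$. Then $X\mapsto X+\ell_0(X)c$ splits $\hat\s$, and~\eqref{eq:J} gives $J(g)=\ell_0\circ\Ad_{g^{-1}}-\ell_0$. Hence $\Gamma_r$ is the coadjoint stabilizer of $\ell_0$ in the group $\iota(\tilde S)$, and it contains the center of this group.

Take $\s=\C H\oplus\C E\subset\mathfrak{sl}(2,\C)$, with $[H,E]=2E$, and $\ell_0(aH+bE)=\operatorname{Re}b$. The corresponding $r$ is the Jordanian $r$-matrix of the real Lie algebra $\mathfrak{sl}(2,\C)$. The stabilizer of $\ell_0$ in the Borel subgroup of $SL(2,\C)$ is $\{\pm1\}$. Its stabilizer in the Borel subgroup of $PSL(2,\C)$, which is the complex $ax+b$ group $\C\rtimes\C^*$, is trivial. We obtain the following.

\begin{corollary}
The Jordanian $r$-matrix has a tight universal quantization for $G=PSL(2,\C)$ and for $G=\C\rtimes\C^*$. For $G=SL(2,\C)$, and for every proper connected cover of $\C\rtimes\C^*$, it has no tight universal quantization, and in particular no universal deformation.
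\end{corollary}

For $\C\rtimes\C^*$ itself a dual unitary $2$-cocycle is constructed in~\cite{BGNT2}. The corollary shows that the choice of the group within its local isomorphism class is essential for results of this kind.

\bigskip

\appendix

\section{Expansion of the twisted convolution}\label{ap:A}

In this appendix we prove Lemma~\ref{lem:conv}. Fix a small closed ball $B\subset\s$ centered at $0$, such that $\log(e^{-X}e^Z)$ is defined and smooth near $B\times B$. We take $\supp\chi\subset B$ so small that for $X,Y\in\supp\chi$ the element $Z=\log(e^Xe^Y)$ lies in the interior of $B$ and satisfies $|Z|\le2(|X|+|Y|)$.

By definition, $[f_1]_t[f_2]_t$ equals
$$
\iint\chi(tX)\chi(tY)f_1(X)\alpha_{e^{tX}}(f_2(Y))\,e^{i\sigma(e^{tX},e^{tY})/t^2}u_{e^{tX}e^{tY}}\,dX\,dY.
$$
Substituting $Y=Y_t(X,Z)=t^{-1}\log(e^{-tX}e^{tZ})$ we get the formula in the lemma, with $h_t(Z)=\int K_t(X,Z)\,dX$ and
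$$
K_t(X,Z)=\chi(tX)\chi(tY_t)f_1(X)\alpha_{e^{tX}}(f_2(Y_t))\,e^{i\sigma(e^{tX},e^{tY_t})/t^2}\det\frac{\partial Y_t}{\partial Z}
$$
for $tX,tZ\in B$, and $K_t=0$ elsewhere.

The determinant, the function $Y_t$ and the phase $\sigma(e^{tX},e^{tY_t})/t^2$ have the form $t^{-k}\theta(tv)$, with $k=0,1,2$ respectively. Here $v=(X,Z)$, and $\theta$ is a smooth function on $B\times B$ vanishing to order $k$ at the origin. For $k\ge1$ Taylor's formula gives
$$
t^{-k}\theta(tv)=\int_0^1\frac{(1-s)^{k-1}}{(k-1)!}\,(d^k\theta)_{stv}(v,\dots,v)\,ds.
$$
So the three functions extend smoothly to $t=0$, and all their derivatives in $(t,X,Z)$ are polynomially bounded in $(X,Z)$, uniformly for $|t|\le1$ and $tv\in B\times B$. By Lemma~\ref{lem:cocycle}, their values at $t=0$ are $1$, $Z-X$ and $\omega(X,Z)/2$.

On the support of $K_t$ we have $|Z|\le2(|X|+|Y_t|)$, and the automorphisms $\alpha_{e^{tX}}$ are equicontinuous on $A^\infty$. Since $f_1$ and $f_2$ are Schwartz functions, all derivatives of $K_t(X,Z)$ in $(t,X,Z)$ decrease rapidly in $(X,Z)$, in every seminorm of $A^\infty$ and uniformly for $|t|\le1$. Hence $t\mapsto h_t$ is a smooth map into $\Sch(\s;A^\infty)$, with $h_0=f_1\times f_2$ and $t\supp h_t\subset B$.

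Finally, if $f_1=k_1\otimes a$ and $f_2=k_2\otimes b$, then $K_t$ is a scalar function, independent of $A$, $a$ and $b$, multiplied by $a\,\alpha_{e^{tX}}(b)$. The $j$th derivative in $t$ of the latter at $t=0$ is $a(X^jb)$, which is a polynomial in $X$ with coefficients of the form $a(vb)$, $v\in\U(\s)$. This proves the last statement of the lemma. \qed

\bigskip

\end{document}
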